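\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{firstorder}{First-order consequence}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Cauchy asymptotics of random multiplicative maxima]{Cauchy asymptotics of the maximum of random multiplicative sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest normalized partial sum
$M^*(x)=\max_{z\le x}|\sum_{n\le z}f(n)|^2/z$ of a Steinhaus or Rademacher
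random multiplicative function. Let $V$ be the critical chaos mass generated
by the Euler product of $f$, and let $\kappa=1$ or $2$ in the two models. We
prove that $M^*(x)/(\kappa V)-\sqrt{\log\log x}$ converges stably to a Cauchy
variable with center $(\log2)/\sqrt\pi$ and scale $\sqrt\pi$. This is the
Darling--Erd\H os theorem for these sums, with a stable law of index one in
place of the Gumbel law. We also express $M^*(x)$ through the mean square of
the Euler product, up to an additive error that vanishes in probability. The
proof combines index-one compensation with Fourier decay of the critical mass
in an auxiliary Gaussian model, and then transfers the result to the primes.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Maximal fluctuations}
Random multiplicative functions model Dirichlet characters and the M\"obius
function. In the Steinhaus model the values $f(p)$ are independent and uniform
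on the unit circle, and $f$ is completely multiplicative. In the Rademacher
model they are independent uniform signs, and $f$ is multiplicative and
supported on squarefree integers. Put $\kappa=1$ in the first model and
$\kappa=2$ in the second. Write $\log_j$ for the $j$-fold logarithm, and set
\[
 M(z)=\sum_{n\le z}f(n),\qquad M^*(x)=\max_{1\le z\le x}\frac{|M(z)|^2}{z}.
\]

For independent signs, Darling and Erd\H os \cite{DE} found the limit law of
this maximum: after subtraction of $2\log_2x+\log_3x$ it is of Gumbel type.
We solve the corresponding problem for multiplicative $f$. The results of
\cite{HarperLarge,Verreault} place $M^*(x)$, in probability, between the orders
$\sqrt{\log_2x}$ and $\sqrt{\log_2x}\,(\log_3x)^{2+\varepsilon}$. We determine
it up to $o(1)$.

Let $\gamma$ be Euler's constant. Define the Euler product and its energy by
\[
 P_y(\tau)=\sum_{p\mid n\Rightarrow p\le y}\frac{f(n)}{n^{1/2+i\tau}},\qquad
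 \mathcal E(y)=\frac{e^{-\gamma}}{2\pi\log y}
 \int_\R\frac{|P_y(\tau)|^2}{1/4+\tau^2}\,d\tau .
\]
The critical chaos mass is the limit in probability
\begin{equation}\label{eq:V}
 V=\lim_{y\to\infty}\sqrt{\log_2y}\;\mathcal E(y),\qquad 0<V<\infty\quad\text{a.s.}
\end{equation}
In the Steinhaus model \eqref{eq:V} is due to Gorodetsky and Wong \cite{GW}.
Section~\ref{sec:transfer} proves it in both models, with the rate that we need.

\subsection{Main results}
Let $\mathcal C$ have density $1/(\pi(1+x^2))$ and be independent of $f$. Put
\[
 \Xi=\frac{\log2}{\sqrt\pi}+\sqrt\pi\,\mathcal C .
\]

\begin{mainthm}[Stable Cauchy limit of the maximum]\label{thm:A}
In both models, as $x\to\infty$,
\[
 \frac{M^*(x)}{\kappa V}-\sqrt{\log_2x}\longrightarrow\Xi
 \qquad\text{stably relative to }\sigma(f).
\]
That is, the left side converges in law to $\Xi$ conditionally on any event in
$\sigma(f)$ of positive probability.
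\end{mainthm}

\begin{firstorder}
The variable $(\log_2x)^{-1/4}\max_{z\le x}|M(z)|/\sqrt z$ converges in
probability to $\sqrt{\kappa V}$.
\end{firstorder}

The second theorem locates the source of the Cauchy variable.

\begin{mainthm}[The maximum and the energy]\label{thm:B}
In both models,
\[
 M^*(x)-\kappa\,\mathcal E(x)\log_2x\longrightarrow0\qquad\text{in probability}.
\]
This statement and Theorem~\ref{thm:A} remain true when $M^*(x)$ is replaced by
the square of $\sup_{\sqrt x\le z\le x}\re M(z)/\sqrt z$.
\end{mainthm}

Here is the picture behind these statements. Put $t=\log_2x$. Given the smaller
primes, $e^{-u/2}M(e^u)$ resembles a stationary Gaussian process of variance
$\mathcal E(x)\approx V/\sqrt t$, observed for a time $e^t$. Its squared
maximum should be about $\kappa t\mathcal E(x)$, with corrections that tend to
zero. The variance itself fluctuates on the scale $1/t$, because small spectral
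intervals carry critical masses with $1/r$ tails. These fluctuations survive
multiplication by $t$.

\subsection{Relation to earlier work}
Harper \cite{HarperLow} showed that the typical size of $M(x)$ is
$\sqrt x(\log_2x)^{-1/4}$ and connected it with critical chaos. Gorodetsky and
Wong \cite{GW} found the limit law at a single point in the Steinhaus model. It
is a Gaussian mixture with variance $V$.

For maxima, Harper \cite{HarperLarge} proved a lower bound of order
$(\log_2x)^{1/4}$ for $|M(z)|/\sqrt z$ by conditional Gaussian approximation.
After work of Lau, Tenenbaum and Wu \cite{LTW} and Caich \cite{Caich}, the
matching exponent in the upper bound was obtained by Durkan and Pearce-Crump
\cite{DPC} and by Verreault \cite{Verreault}. Verreault's bound loses a factor
$(\log_3x)^{1+\varepsilon}$, and he conjectures that the almost-sure upper limit
in the Steinhaus model is $\sqrt V$. Buraczewski and Iksanov \cite{BI1,BI2}
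prove laws of the iterated logarithm with random normalization for Rademacher
sums. Guo \cite{Guo} obtains the exact almost-sure order for coefficients of
holomorphic chaos. These works concern the leading order of almost-sure upper
limits, which we do not study. Theorem~\ref{thm:A} concerns the distribution of
the maximum and requires relative precision $o((\log_2x)^{-1/2})$.

Our method comes from the paper of Cai, Chen, Fang and Guo \cite{CCFG} on
Fourier coefficients of critical chaos on the circle. Their key idea is that a
sum of critical cell masses can have an uncentered Cauchy limit: the capped
first moment of a cell need not be known exactly, because its coefficient
cancels. There the cancellation is caused by a spatial phase. Here it takes
place across scales. We also adapt their martingale proof of a Seneta--Heyde
rate, and their device of controlling heavy cells once for a whole block of
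frequencies.

Fluctuations of index one at criticality were found for branching Brownian
motion by Maillard and Pain \cite{MP1,MP2}. Theorem~\ref{thm:cauchy} below is
the analogue, for our field, of their result on the additive martingale, and the
kernel in its proof is theirs. Gaussian approximation of random Euler products
goes back to Saksman and Webb \cite{SW}. Barriers imposed from a late time are
used as in \cite{BM}.

\subsection{Proof strategy}
We replace the large primes by a Gaussian noise and reveal it through smooth,
overlapping scales. The normalized partial sums become continuous martingales,
and the energy becomes a positive martingale $W_s$.

Lemma~\ref{lem:flux} bounds the fluctuations of $W_s$ by the mass that passes
near the critical barrier. It yields a local Seneta--Heyde rate and Fourier
decay. Proposition~\ref{prop:LK} derives a L\'evy--Khintchine formula by size
biasing, in the manner of the Stein--Chen method. An exact Brownian identity
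removes its logarithmic centering and leaves $\Xi$.

For the maximum we cut the range into windows. In each window we remove a few
heavy spectral cells. They are too narrow to produce a large maximum. The
brackets of the remaining martingales are then known to high accuracy. This
gives the upper bound directly, and the lower bound by a Sudakov--Fernique
argument. It matters that errors are added to variances and not to amplitudes.

\subsection{Organization}
Section~\ref{sec:model} sets up the auxiliary field, and Section~\ref{sec:coarse}
contains the estimates for its mass. Section~\ref{sec:cauchy} proves the Cauchy
limit of the mass, and Section~\ref{sec:max} compares the maximum with the mass.
Section~\ref{sec:transfer} deduces Theorems~\ref{thm:A} and~\ref{thm:B}. Three
supporting lemmas are proved in Appendix~\ref{sec:app}.

\section{Construction, localization and the stationary coupling}\label{sec:model}
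From now on $t$ is a large parameter and $\ell=(\log t)^3$. We write
$A\lesssim B$ for $A\le C\ell^CB$. A quantity is \emph{negligible} if it is
$O(t^{-A})$ for every $A$. An event is \emph{overwhelming} if its complement has
negligible probability. It holds \emph{with high probability} if its probability
tends to one. Estimates are uniform over the weights and data introduced below.
We fix a smooth nondecreasing $\eta$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$
on $[1,\infty)$.

\subsection{The auxiliary field}
Fix an even probability density $\chi$ supported in $[-1,1]$, with $\sqrt\chi$
smooth. For $v>0$ put $\psi_s(v)=v^{-1}\chi(\log v-s)$. Then
\[
 \int\psi_s(v)\,dv=1,\quad \int_\R\psi_s(v)\,ds=\frac1v,\quad
 \|\psi_s\|_\infty\le Ce^{-s},\quad\|\psi_s'\|_\infty\le Ce^{-2s}.
\]
Let $\mathbb W$ be a white noise on $\R\times(0,\infty)$ with
$\E|\mathbb W(A)|^2=|A|$. It is circular complex if $\kappa=1$ and real if
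$\kappa=2$. Let $(\F_s)$ be its filtration in the first variable, with any
independent data included in $\F_0$. For $s\ge0$ set
\[
 G_s(\xi)=\int_0^s\!\!\int e^{-i\xi v}\sqrt{\psi_r(v)}\,\mathbb W(dr,dv),\qquad
 F_s=\exp\bigl(G_s-\tfrac12\langle G,G\rangle_s\bigr),
\]
\[
 X_s=2\re G_s,\qquad w_s=e^{-s}|F_s|^2=e^{s-R_s},\qquad W_s(\phi)=\int\phi w_s\,d\xi .
\]
The middle formula defines $R_s$. We have $dF=F\,dG$ and $dw=w\,dX$. With the
Schwartz function $k(x)=\int\psi_0(v)\cos(xv)\,dv$,
\begin{equation}\label{eq:cov}
 d\langle X(\xi),X(\xi')\rangle_s
 =2\bigl\{k(e^s(\xi-\xi'))+(\kappa-1)k(e^s(\xi+\xi'))\bigr\}ds .
\end{equation}
By Plancherel, for predictable $a_s$,
\begin{equation}\label{eq:bracket}
 \iint a_s(\xi)\,dX_s(\xi)\,d\xi\quad\text{has bracket density at most }Ce^{-s}\|a_s\|_2^2 .
\end{equation}

Write $\check A(u)=(2\pi)^{-1/2}\int A(\xi)e^{iu\xi}d\xi$. For a predictable
family $A_s\in L^2$ with bounded support, define
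\[
 \mathcal I[A](u)=\iint\check A_s(u-v)\sqrt{\psi_s(v)}\,\mathbb W(ds,dv)
 =\Bigl(\int A_s\,dG_s\Bigr)^{\!\vee}(u).
\]
The covariation density of $\mathcal I[A](u)$ and $\overline{\mathcal I[B](u')}$ is
\[
 q_s[A,B](u,u')=\int\psi_s(v)\check A_s(u-v)\overline{\check B_s(u'-v)}\,dv .
\]
If the supports of $A_s$ and $B_s$ are at distance $r\ge0$, then Schur's test for
the kernel $\widehat\psi_0(e^s(\xi-\xi'))$ gives
\begin{equation}\label{eq:q}
 |q_s[A,B]|\le Ce^{-s}(1+e^sr)^{-1}\|A_s\|_2\|B_s\|_2 .
\end{equation}
The real parts of $\mathcal I[A](u)$ and $\mathcal I[A](u')$ have covariation
density $\frac\kappa2\re q_s[A,A](u,u')$. For $\kappa=2$ this uses the symmetry
$A_s(-\xi)=\overline{A_s(\xi)}$, which will hold wherever we apply it.

Let $\nu_{r,s}$ be the convolution exponential of $\int_r^s\psi_{r'}dr'$. It is a
positive measure on $[0,\infty)$ of mass $e^{s-r}$. If $A_s=aF_s$ with $a$
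measurable for $\F_r$, the Gaussian two-point function gives
\begin{equation}\label{eq:two}
 \E[\check A_s(x)\overline{\check A_s(x')}\mid\F_r]
 =\int\check A_r(x-v)\overline{\check A_r(x'-v)}\,\nu_{r,s}(dv).
\end{equation}
After tilting by $w_s(\xi)$, the variable $\partial_\xi\log F_s(\xi)$ is Gaussian
with mean and standard deviation $O(e^s)$. Hence
\begin{equation}\label{eq:der}
 \E|\partial_\xi F_s(\xi)|^2\le Ce^{3s}.
\end{equation}

For $n\ge1$, let $F^{(n)}_s$ be defined with the noise restricted to $v\le e^n$.
It equals $F_s$ for $s\le n-1$ and is constant for $s\ge n+1$. Since $\chi$ is
even, $\E|F^{(n)}_{n+1}|^2=e^n$. The restriction only decreases $\psi_s$. It
preserves \eqref{eq:bracket}, \eqref{eq:der}, \eqref{eq:q} with $r=0$,
\eqref{eq:two} with a smaller measure, and the next lemma.

\subsection{Maximal inequalities and barriers}

\begin{lemma}\label{lem:max}
The following assertions hold.
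\begin{enumerate}
\item[(i)] \textup{Finite families.} Let $U^1,\dots,U^m$ be continuous martingales
started at zero, whose terminal brackets are all at most a random variable $Q$.
Their terminal values satisfy $\E\max_j|U^j|\le C\log^2(2m)(\E Q)^{1/2}$.
\item[(ii)] \textup{Narrow spectra.} Suppose that $A_s=0$ for $s>s_1$, and that all
$A_s$ are supported in one interval, possibly random, of length $B$. For
deterministic $Q$ and $p\ge2+\log_+(Be^{s_1})$,
\[
 \Prob\Bigl(\|\mathcal I[A]\|_\infty>C\sqrt{pQ},\ \int e^{-s}\|A_s\|_2^2\,ds\le Q\Bigr)\le e^{-p}.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:renewal}
Fix $b\ge0$ and put $p_s=e^b\,\psi_s*\nu_{b,s}$ for $s\ge b$. Then $0\le p_s\le C$
and $|p_s'|\le Ce^{-s}$. If $\lambda\ge b+\ell$ and $e^{\lambda-1}<u\le e^\lambda$, then
\[
 \int_{\lambda-\ell}^{\lambda+2}p_s(u)\,ds=e^{-\gamma}+O(e^{-\ell}).
\]
\end{lemma}

\begin{lemma}\label{lem:barrier}
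Let $\Omega_t$ be the event that $|\partial_\xi R_s(\xi)|\le t^2e^s$ and
$R_s(\xi)>-\ell$ for all $s\le t^3$ and $|\xi|\le2t^{40}$. Then
$\Prob(\Omega_t^c)\le t^Ce^{-\ell}$.
\end{lemma}

The proofs are in Appendix~\ref{sec:app}.

\subsection{Comparison with the stationary field}\label{sec:stat}
For $\kappa=1$ the field $X$ is stationary, and
$(X_{a+s}-X_a)(e^{-a}\xi)$ is a copy of $X$ independent of $\F_a$. Write
$k=\varrho*\varrho$ with $\varrho$ real, even and Schwartz. In law,
\begin{equation}\label{eq:white}
 X_s(\xi)=\sqrt2\int_0^s\!\!\int_\R e^{r/2}\varrho(e^r(\xi-y))\,\mathbb B(dr,dy)
\end{equation}
for a real white noise $\mathbb B$. The field with $\kappa=2$ is obtained by
adding $\varrho(e^r(\xi+y))$ to the kernel and integrating over $y>0$ only. For
$\xi\ge t$ the two versions differ by a variable of negligible variance,
uniformly in $s$.

For centered jointly Gaussian $Y,Y'$, the total variation distance between two
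Gaussian shifts gives
\begin{equation}\label{eq:TV}
 \E\bigl|e^{Y-\E Y^2/2}-e^{Y'-\E Y'^2/2}\bigr|\le\|Y-Y'\|_{L^2}.
\end{equation}
Thus, when $\kappa=2$, we can adjoin a stationary field with density $w^\circ$ such that
\begin{equation}\label{eq:couple}
 \sup_{s\ge0,\ \xi\ge t}\E|w_s(\xi)-w_s^\circ(\xi)|\quad\text{is negligible}.
\end{equation}
In that case $w_s$ is even. An even $\phi$ supported in $|\xi|\ge t$ therefore
corresponds to $2\phi\1_{\{\xi>0\}}$ in the stationary model.

\section{Quantitative coarse-measure estimates}\label{sec:coarse}
The field is stationary in this section, except in Proposition~\ref{prop:coarse}.
A \emph{weight} is a Borel function $0\le\phi\le t$ supported in
$[-t^{40},t^{40}]$, with $\int\phi\le\ell$. It is \emph{smooth} if it is $C^1$ and
$|\phi'|\le t$. Put
\[
 I_s(\xi)=\1_{\{\min_{r\le s}R_r(\xi)>-\ell\}},\qquad \overline W_s(\phi)=\int\phi I_sw_s .
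\]
On $\Omega_t$ we have $\overline W_s=W_s$ for $s\le t^3$. We often omit $\phi$.

The rooted law $\Q_{n,\xi}$ has density $w_n(\xi)$. It adds
$2\int_0^{s\wedge n}k(e^r(\cdot-\xi))dr$ to $X_s$. Under it, $R_s(\xi)$ is a
Brownian motion of variance $2s$ until time $n$, and has drift $2$ afterwards.
Started at $x>0$, such a Brownian motion stays positive for a time $r$ with probability
\[
 h_r(x)=(\pi r)^{-1/2}\int_0^xe^{-y^2/4r}dy .
\]
The reflection principle gives, for $s\le n$ and $\Q=\Q_{n,\xi}$,
\begin{equation}\label{eq:ballot}
 \Q(I_s=1)\le\frac\ell{\sqrt s},\quad
 \Q(I_s=1,R_s\le5\ell)\lesssim(1+s)^{-3/2},\quad
 \E_\Q[I_s(R_s+\ell)^3]\lesssim1+s .
\end{equation}
Also $\E[I_nw_n\mid\F_s]=I_sw_sh_{n-s}(R_s+\ell)$.

\subsection{Mass near the barrier}

\begin{lemma}\label{lem:flux}
Let $s_0<\dots<s_m$ have gaps at most one, with $m\le2t^3$. Let
$H_s=c\,h_{n-s}+c'h_{n'-s}$, where $s_m\le n,n'\le t^3$ and $|c|,|c'|\le t^2$. Put
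$U_s=I_sw_sH_s(R_s+\ell)$. For a weight $\phi$ and a family $\mathcal A$ of at most
$e^{2t}$ deterministic functions bounded by one,
\[
 \E\max_{a\in\mathcal A}\Bigl|\int a\phi\,(U_{s_m}-U_{s_0})\Bigr|
 \lesssim\sum_{j=1}^m(1+s_j)^{-3/2}\sup_{0<x\le3\ell}|H_{s_j}(x)|+t^{-100}.
\]
\end{lemma}

\begin{proof}
For each $\xi$, $U_s(\xi)$ is a martingale. Let $\zeta_j(\xi)$ be the first time
in $[s_{j-1},s_j]$ at which $R_s(\xi)\le\ell$, or $s_j$ if there is none. By
optional stopping and rooting,
\[
 \E|U_{s_j}-U_{\zeta_j}|\le2\E[|U_{s_j}|;\zeta_j<s_j]
 =2\E_\Q[I_{s_j}|H_{s_j}(R_{s_j}+\ell)|;\zeta_j<s_j].
\]
The event $\{\zeta_j<s_j,\ R_{s_j}>2\ell\}$ has negligible $\Q$-probability. So
\eqref{eq:ballot} bounds these terms by the stated sum, for all $a$ at once.

Between $s_{j-1}$ and $\zeta_j$ we have $dU_s=I_sw_s(H_s-\partial_xH_s)\,dX_s$.
There $w_s\le e^{s-\ell}$, and $|H_s|+|\partial_xH_s|\le Ct^2$ because $x\ge2\ell$.
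By \eqref{eq:bracket}, the integrals of these increments against $a\phi$ have
total bracket at most $t^Ce^{-\ell}\int_0^{t^3}W_s\,ds$. This bound has negligible
mean and does not depend on $a$. Apply Lemma~\ref{lem:max}(i).
\end{proof}

\begin{theorem}[Local Seneta--Heyde rate]\label{thm:SH}
Let $\phi$ be a weight, let $\mathcal A$ be as above, and let all times be at most $t^3$.
\begin{enumerate}
\item[(i)] For $1\le s\le n$,
\[
 \E\max_{a\in\mathcal A}\bigl|\overline W_n(a\phi)-\E[\overline W_n(a\phi)\mid\F_s]\bigr|
 \lesssim\frac{\sqrt{n-s+1}}{n\sqrt s}.
\]
\item[(ii)] For $n\ge4$ and $0\le d\le n/2$,
\[
 \E\bigl|\sqrt{n+d}\,\overline W_{n+d}-\sqrt n\,\overline W_n\bigr|\lesssim\frac{\sqrt{d+1}}n .
\]
\item[(iii)] The limit $D(\phi)=\lim_{s\to\infty}\sqrt{\pi s}\,W_s(\phi)$ exists in
probability, and
\[
 \E\min\bigl\{e^\ell,|\sqrt{\pi n}\,W_n(\phi)-D(\phi)|\bigr\}\lesssim(1+n)^{-1/2}.
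\]
\end{enumerate}
\end{theorem}

\begin{proof}
For $x\le3\ell$ we have $h_{n-r}(x)\lesssim(1+n-r)^{-1/2}$. Summing
$r^{-3/2}(1+n-r)^{-1/2}$ over unit steps in $[s,n]$ gives (i).

For (ii), put $s_*=n-\max(d,1)$. By (i), conditioning both terms on $\F_{s_*}$
costs $\lesssim\sqrt{d+1}/n$. On $[0,s_*]$ take
$H_s=\sqrt{n+d}\,h_{n+d-s}-\sqrt n\,h_{n-s}$. Differentiation of
\[
 \partial_x\bigl[\sqrt{\pi n}\,h_{n-s}(x)\bigr]=\sqrt{n/(n-s)}\;e^{-x^2/4(n-s)}
\]
in $n$ gives $|H_s(x)|\lesssim d(1+s)n^{-1/2}(n-s)^{-3/2}$ for $x\le3\ell$. The
initial value $H_0(\ell)\int\phi$ and the sum in Lemma~\ref{lem:flux} are therefore
\[
 \lesssim dn^{-1/2}\sum_{0\le s\le s_*}(1+s)^{-1/2}(n-s)^{-3/2}\le C\sqrt{d+1}/n .
\]

For (iii), let $n\ge4$ and $n_j=(3/2)^jn$. Apply (ii) and Lemma~\ref{lem:barrier}
on $[n_j,n_{j+1}]$, with $t$ replaced by $t_j=\max(t^2,n_j)$. The corresponding
barrier is $\ell_j\ge8\ell$. The capped first moment of the $j$th increment is
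at most $C\ell_j^Cn_j^{-1/2}+t_j^Ce^{\ell-\ell_j}$. These bounds sum to
$\lesssim n^{-1/2}$. This proves convergence and the rate. For $n<4$, compare
with $n=4$ and use $\E W_n\le\ell$.
\end{proof}

\subsection{Windows and their coarse times}\label{sec:windows}
Starting from $t_0=t$, define
\[
 d_i=\max(t-t_i,\sqrt t),\quad L_i=\lceil d_i^{0.9}\rceil,\quad
 t_{i+1}=t_i-L_i,\quad b_i=t_i-2L_i,
\]
for as long as $t_i\ge t/\ell^3$. The \emph{windows} $(e^{t_{i+1}},e^{t_i}]$ cover
$[e^{t/\ell^3},e^t]$. We have $b_i\ge t/(2\ell^3)$ and $t-b_i\le3d_i$. Only
$O(d^{0.1})$ indices have $d_i\in[d,2d]$. Hence
\begin{equation}\label{eq:sum}
 \sum_id_i^{-0.11}\longrightarrow0 .
\end{equation}
When one window is fixed we drop the index. We then put $\ell'=3\ell\sqrt L$ and
\[
 N_s=\int\phi\,\1_{\{R_b\le\ell'+2\}}w_s\,d\xi\quad(s\ge b),\qquad
 \sigma=d^{0.91}t^{-3/2}.
\]

\begin{proposition}\label{prop:coarse}
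Let $\kappa\in\{1,2\}$. Let $\phi$ be a smooth weight supported in $|\xi|\ge t$,
and even if $\kappa=2$. With high probability, the following hold.
\begin{enumerate}
\item[(i)] \textup{Total masses.} $\sqrt t\,W_t\le\ell^3$, and in every window
$|\sqrt b\,W_b-\sqrt t\,W_t|\le d^{0.7}/t$.
\item[(ii)] \textup{Masses near the barrier.} In every window $N_b\le\sigma$.
\item[(iii)] \textup{Fourier decay.} For $u\in e^{-\ell}\mathbb Z$ with $|u|\le e^t$,
\[
 |W_{b_0}(e^{iu\xi}\phi)|\le
 \begin{cases}
 t^{-0.54},&\log|u|\ge t^{0.1},\\
 t^{-0.96},&\log|u|\ge t/2,\\
 t^{-1.1},&\log|u|\ge t-t^{0.6}.
 \end{cases}
\]
\end{enumerate}
\end{proposition}

\begin{proof}
First let $\kappa=1$. The bound on $W_t$ follows from \eqref{eq:ballot}. Chaining
Theorem~\ref{thm:SH}(ii) gives
$\E|\sqrt b\,\overline W_b-\sqrt t\,\overline W_t|\lesssim\sqrt d/t$. Markov's
inequality and \eqref{eq:sum} prove (i).

For (ii), let $L'=\ell^2L$. If $R_b\le\ell'+3$, then $1-h_{L'}(R_b+\ell)\ge c>0$. Thus
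\begin{align*}
 c\,\overline W_b(\phi\1_{\{R_b\le\ell'+3\}})
 &\le\overline W_b-\E[\overline W_{b+L'}\mid\F_b]\\
 &\le\frac{L'}b\overline W_b+b^{-1/2}
 \bigl|\E[\sqrt b\,\overline W_b-\sqrt{b+L'}\,\overline W_{b+L'}\mid\F_b]\bigr|.
\end{align*}
On the event (i), the first term is $\lesssim Lt^{-3/2}$. The second has mean
$\lesssim\sqrt L\,t^{-3/2}$. Use \eqref{eq:sum} again.

For (iii), let $s+\ell$ be one of the three thresholds. Theorem~\ref{thm:SH}(i)
allows conditioning on $\F_s$ at a mean cost $\lesssim t^{-0.55}$, $t^{-1}$ and
$t^{-1.2}$, respectively. On $\Omega_t$ the conditional mean is
$\int e^{iu\xi}\phi w_sh_{b_0-s}(R_s+\ell)\,d\xi$. Integration by parts bounds it,
for all $|u|\ge e^{s+\ell}$, by $t^Ce^{-\ell}\int_{|\xi|\le t^{40}}w_s$. This has
negligible mean.

For $\kappa=2$ use \eqref{eq:couple} at the $O(t)$ times involved. The preceding
arguments allow any constant factor in the thresholds. For (ii), also use
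$w\1_{\{w\ge c\}}\le2|w-w^\circ|+2w^\circ\1_{\{w^\circ\ge c/2\}}$.
\end{proof}

\section{Critical compensation and the Cauchy limit}\label{sec:cauchy}
The field is stationary throughout this section.

\begin{theorem}\label{thm:cauchy}
Let $\phi=\phi_t$ be random smooth weights independent of $X$. Suppose that
$\lim_{A\to\infty}\limsup_{t\to\infty}\Prob(D(\phi)\notin[A^{-1},A])=0$. Then
\[
 \sqrt t\left(\frac{\sqrt{\pi t}\,W_t(\phi)}{D(\phi)}-1\right)\longrightarrow\Xi
 \qquad\text{in law}.
\]
\end{theorem}

\subsection{The capped first moment of a cell}
Let $D_0=D(\1_{[0,1]})$. On bounded sets, $X_n/\sqrt2$ has covariance
$-\log(|\xi-\xi'|\vee e^{-n})+O(1)$. Away from the diagonal this converges
uniformly to $-\log|\xi-\xi'|$ plus a smooth function.

We use two known results. First, two approximations whose covariances differ
boundedly, and asymptotically agree off the diagonal, have the same limiting
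chaos in law if one of them has a nonatomic limit \cite[Theorem 1.1]{JS}. So
$D_0/\sqrt\pi$ has the law of the mass of $[0,1]$ under critical chaos in the
Seneta--Heyde normalization \cite{DRSV}. Second, for a smooth covariance
remainder this mass exceeds $x$ with probability $(1+o(1))/(\sqrt\pi x)$
\cite[Theorem 1.2]{Wong}. Thus
\begin{equation}\label{eq:tail}
 x\,\Prob(D_0>x)\longrightarrow1\qquad(x\to\infty).
\end{equation}

\begin{lemma}\label{lem:cap}
For $0<\epsilon<1/2$ and $\re z\ge0$, put $c_\epsilon=\E\min(D_0,1/\epsilon)$ and write
\[
 \epsilon^{-1}\E[1-e^{-\epsilon zD_0}]=c_\epsilon z+J_\epsilon(z).
\]
Then $c_\epsilon\le C\log(1/\epsilon)$ and $|J_\epsilon(z)|\le C(|z|^{0.9}+|z|^{1.1})$.
As $\epsilon\to0$, $J_\epsilon(z)\to-z(\gamma+\log z)$ locally uniformly.
\end{lemma}

\begin{proof}
Let $\mathfrak n_\epsilon$ be $\epsilon^{-1}$ times the law of $\epsilon D_0$. By
\eqref{eq:tail}, $\mathfrak n_\epsilon((x,\infty))$ is at most $C/x$ and tends to
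$1/x$. We have
\[
 J_\epsilon(z)=\int\bigl(1-e^{-zx}-z\min(x,1)\bigr)\mathfrak n_\epsilon(dx).
\]
The integrand is bounded, continuous and $O(x^2)$ at zero, locally uniformly in
$z$. So the integral tends to its value for $x^{-2}dx$, which is
$-z(\gamma+\log z)$. Replacing the cap $1$ by $1/|z|$ costs $C|z||\log|z||$. The
new integrand is at most $C\min(1,|zx|^2)$, whose integral is at most $C|z|$.
\end{proof}

\subsection{A L\'evy--Khintchine formula}
Let $\varphi\in C_c^1(\R)$ be deterministic, with
\begin{equation}\label{eq:sparse}
 0\le\varphi\le e^{-2\ell},\qquad\int\varphi\le1,\qquad\|\varphi'\|_1\le t^{50}.
\end{equation}
Where $\varphi>0$ put $\rho=\log(1/\varphi)-\ell$. Define
\[
 \Pi(ds)=\Bigl(\int\varphi(\xi)\frac{\rho(\xi)}{2\sqrt\pi\,s^{3/2}}
 e^{-\rho(\xi)^2/4s}\,d\xi\Bigr)ds .
\]
This is the $\varphi$-mixture of the laws of the time at which a Brownian motion
of variance $2s$ first descends by $\rho(\xi)$. Let $1\le n_1\le n_2\le t^2$ and
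$1\le\re z_j\le|z_j|\le t^2$. Set
\[
 \mathcal L(\varphi)=\sum_{j=1}^2z_jW_{n_j}(\varphi),\qquad
 \mathcal L_s(B)=e^{-\ell}\sum_{j:\,n_j>s}z_jW_{n_j-s}(\1_B),
\]
\[
 \Phi(y)=\E e^{-y\mathcal L(\varphi)},\qquad
 \Lambda(y)=y\sum_jz_j\Pi([n_j,\infty))
 +e^\ell\int\E\bigl[1-e^{-y\mathcal L_s([0,1])}\bigr]\Pi(ds).
\]

\begin{proposition}\label{prop:LK}
The quantity $\Phi'(y)+\Lambda'(y)\Phi(y)$ is negligible, uniformly for $0\le y\le1$.
\end{proposition}

\begin{proof}
If $x_j,x_j'\ge0$ and $|x_j-x_j'|\le\delta(1+x_j)$ with $\delta\le1/2$, then
\[
 \bigl|e^{-y\sum z_jx_j}-e^{-y\sum z_jx_j'}\bigr|\le Ct^2\delta .
\]
So we may alter the masses by negligible additive or relative errors on
overwhelming events. By rooting,
\begin{equation}\label{eq:palm}
 -\Phi'(y)=\sum_iz_i\int\varphi(\xi)\,\E_{\Q_{n_i,\xi}}e^{-y\mathcal L(\varphi)}\,d\xi .
\end{equation}
Put $r_0=e^{-\ell/10}$ and $B=[-r_0,r_0]$. We have
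$\int\sup_{\xi+B}|\varphi-\varphi(\xi)|\,d\xi\le2r_0\|\varphi'\|_1$. Hence, outside
a set of negligible $\varphi$-mass, $|\varphi/\varphi(\xi)-1|\le\sqrt{r_0}$ on
$\xi+B$. Fix such a point $\xi$ and an index $i$, and write $\Q=\Q_{n_i,\xi}$.

\emph{Separation of the root.}
Realize $\Q$ by adding the deterministic shift to \eqref{eq:white}. Exchange
$\mathbb B$ with an independent copy on the strip of points within $e^{\ell/4}$ of
$\xi$. This gives two independent fields: $X^0$ keeps the noise outside the
strip, and $X^1$ keeps the noise inside.

At distances above $e^{\ell/2}$ from $\xi$, the shift is negligible, and
\eqref{eq:TV} allows us to replace $X$ by $X^0$. The $X^0$-mass at smaller
distances has mean at most $2e^{-3\ell/2}$. At distances between $r_0$ and
$e^{\ell/2}$ we have $\E_\Q w_n\le Cr_0^{-2}$, so the mean mass there is at most
$Ce^{-\ell}$. On $\xi+B$, the difference $X_{n_j}-X^1_{n_j}$ and its derivative
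have negligible variance, so its supremum is negligible on an overwhelming
event. By independence of $X^0$ and $X^1$,
\begin{equation}\label{eq:factor}
 \E_\Q e^{-y\mathcal L(\varphi)}
 =\Phi(y)\,\E_\Q e^{-y\varphi(\xi)\mathcal L(\1_{\xi+B})}+\text{negligible}.
\end{equation}

\emph{Stopping the root.}
Let $\beta_s=\log(1/\varphi(\xi))+R_s(\xi)$, and let $\zeta$ be its hitting time
of $\ell$. Put $\zeta'=\zeta$ if $\zeta<n_i$, and $\zeta'=\infty$ otherwise. The
following events are overwhelming under $\Q$.
\begin{enumerate}
\item[(a)] $X_s(\xi)$ oscillates by at most $\log t$ on each unit interval in $[0,n_2]$.
\item[(b)] $\beta_s\ge\ell/2$ for $s\le\zeta'+\ell/10$.
\item[(c)] $|\partial X_s|\le2t^2e^s$ on $\xi+B$, for $s\le n_2$.
\end{enumerate}
For (b) when $\zeta'=\infty$, use the positive drift after time $n_i$.

Let $|\xi'-\xi|=e^{-s}$ and $k_r=k(e^{r-s})$. Gaussian regression on the root path gives
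\[
 \E_\Q[w_n(\xi')\mid\beta]=\exp\Bigl(\int_0^nk_r\,dX_r(\xi)-\int_0^nk_r^2\,dr\Bigr).
\]
Both $k_r-\1_{\{r<s\}}$ and $\partial_rk_r$ are $O(e^{-|r-s|})$. On (a),
integration by parts therefore bounds the right side by $t^Cw_{s\wedge n}(\xi)$.
So the points with $s$ in a set $S$ contribute to $\varphi(\xi)W_n$ a conditional
mean of at most
\[
 t^C\int_Se^{-\beta_{s\wedge n}-(s-n)_+}\,ds .
\]
By (b), all of $\xi+B$ may be discarded at time $n_j$ if $\zeta'\ge n_j$.
Otherwise we may discard everything except $\xi+e^{-\zeta}B$. On that interval,
(c) shows that $\varphi(\xi)w_\zeta=e^{\zeta-\ell}$ up to a negligible relative
error. Given $\F_\zeta$, the rescaled future has law $\Q_{n_i-\zeta,0}$. Hence the
last expectation in \eqref{eq:factor} equals, up to a negligible error,
\[
 \Q(\zeta\ge n_i)+\int_0^{n_i}\E_{\Q_{n_i-s,0}}\bigl[e^{-y\mathcal L_s(B)}\bigr]\,\Q(\zeta\in ds).
\]

\emph{Return to a unit cell.}
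Let $x\in[r_0,1-r_0]$. Under a law rooted at $x$, the set $[0,1]\setminus(x+B)$
has mean mass at most $Cr_0^{-2}$. This is negligible after multiplication by
$e^{-\ell}$. By stationarity and averaging over $x$,
\[
 \E_{\Q_{n_i-s,0}}e^{-y\mathcal L_s(B)}
 =\E\bigl[W_{n_i-s}(\1_{[0,1]})e^{-y\mathcal L_s([0,1])}\bigr]+\text{negligible}.
\]
Substitute these formulas in \eqref{eq:palm}. The main term is exactly
$\Lambda'(y)\Phi(y)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cauchy}}
\emph{The coarse weight.}
Take $a=t^{0.4}$, $n_1=t-a$ and $n_2=t^2$. Put
\[
 \phi_a=\phi\,\eta(R_a-3\ell),\qquad
 \varphi(\xi)=e^{-a}(\phi_aw_a)(e^{-a}\xi),\qquad m_j=\int\varphi\rho^j .
\]
Given $\F_a$, the pair $(W_{a+n_j}(\phi_a))_j$ has the law of $(W_{n_j}(\varphi))_j$
for a fresh field. By \eqref{eq:ballot},
$\E\overline W_{a+n_j}(\phi-\phi_a)\lesssim a^{-3/2}n_j^{-1/2}$. Both
$\sqrt t\,a^{-3/2}$ and $a/\sqrt t$ equal $t^{-0.1}$. With Theorem~\ref{thm:SH}(iii)
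we obtain, in probability,
\begin{equation}\label{eq:Delta}
 \Delta:=\sqrt{\pi t}\bigl(\sqrt{n_1}\,W_{a+n_1}(\phi_a)-\sqrt{n_2}\,W_{a+n_2}(\phi_a)\bigr)
 =\sqrt t\bigl(\sqrt{\pi t}\,W_t(\phi)-D(\phi)\bigr)+o(1).
\end{equation}

In the original coordinates, $\rho=R_a-\ell-\log\phi_a$. Every weight satisfies
$\int\phi|\log\phi|^3\lesssim1$, and $\eta|\log\eta|^3$ is bounded. So
\eqref{eq:ballot} and Lemma~\ref{lem:barrier} show that, with high probability,
\eqref{eq:sparse} holds and
\begin{equation}\label{eq:mj}
 m_0\le t^{-0.19},\qquad m_1\le m_2\le m_3\le t^{0.41}.
\end{equation}
They also show that $m_1-\int\phi I_aw_a(R_a+\ell)\to0$ in probability. Now
$|\sqrt{\pi t}\,h_{t-a}(x)-x|\le C(ax+x^3)/t$. By \eqref{eq:ballot} and
Theorem~\ref{thm:SH}(i), the last integral is $\sqrt{\pi t}\,\overline W_t+o(1)$ in
$L^1$. Therefore $m_1-D(\phi)\to0$ in probability.

\emph{Replacement by critical masses.}
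Condition on $\F_a$, with \eqref{eq:sparse} and \eqref{eq:mj} in force. Let $m_1$
and $|\theta|$ lie in a fixed compact subset of $(0,\infty)$. Choose
\[
 \alpha_1=t^{-1}-i\theta,\quad\alpha_2=t^{-1}+i\theta,\quad
 z_j=\alpha_j\sqrt{\pi tn_j},\quad\epsilon=\sqrt t\,e^{-\ell},
\]
\[
 \alpha(s)=\sum_{j:\,n_j>s}\alpha_j(1-s/n_j)^{-1/2}.
\]
In $\Lambda$ we replace $\mathcal L_s([0,1])$ by $\epsilon\alpha(s)D_0$. The function
$e^{-z}$ is bounded and Lipschitz on $\re z\ge0$. By Theorem~\ref{thm:SH}(iii), the
error is
\[
 \lesssim\sum_j\sqrt{tn_j}\int_0^{n_j}\frac{\Pi(ds)}{\sqrt{(n_j-s)(1+n_j-s)}}
 \lesssim m_0+t^{-1/2}.
\]
Here we used the total mass $m_0$ for $s\le n_j/2$, and
$\Pi(ds)\le m_1s^{-3/2}ds$ afterwards. Lemma~\ref{lem:cap} now gives
\begin{equation}\label{eq:Lambda}
 \Lambda(y)=y\sum_jz_j\Pi([n_j,\infty))+yc_\epsilon\sqrt t\int\alpha\,d\Pi
 +\sqrt t\int J_\epsilon(y\alpha)\,d\Pi+o(1).
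\end{equation}

\emph{Cancellation of the centers.}
Since $\sqrt{\pi n}\,\Pi([n,\infty))=m_1+O(m_3/n)$ and $\alpha_1+\alpha_2=2/t$, the
first term is $O(t^{-0.09})$. Decomposing the Brownian transition density at the
first passage time gives the exact identity
\[
 \int_0^n(1-s/n)^{-1/2}\,\Pi(ds)=\int\varphi\,e^{-\rho^2/4n}=m_0+O(m_2/n).
\]
Hence the second term is $O(\ell t^{-0.09})$. Only the bound $c_\epsilon\le C\ell$
has been used.

\emph{The limiting exponent.}
Put $s=rn_1$ in the third term. The density of $\sqrt t\,\Pi$ in $r$ is at most
$Cr^{-3/2}$, and for fixed $r$ it equals $m_1r^{-3/2}/(2\sqrt\pi)+o(1)$. Also
\[
 \alpha(rn_1)=-i\theta K(r)+o(1),\qquad K(r)=(1-r)^{-1/2}\1_{\{r<1\}}-1 .
\]
By the bound on $J_\epsilon$, the ranges $s\le1$ and $s\ge n_2/2$ contribute
$O(t^{-0.4})$. Elsewhere $|\alpha|\le Cr$ for $r\le1/2$, and
$|\alpha|\le C(1+|K|)$ in general. Thus $\Lambda$ is bounded on $[0,1]$, and
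dominated convergence applies.

For $r<1$, the substitution $\sqrt r=2x/(1+x^2)$ gives $K=2x^2/(1-x^2)$ and
$Kr^{-3/2}dr=2\,dx$. It follows that
\[
 \int_0^\infty\frac{K\,dr}{r^{3/2}}=0,\qquad
 \int_0^\infty\frac{|K|\,dr}{r^{3/2}}=4,\qquad
 \int_0^\infty\frac{K\log|K|\,dr}{r^{3/2}}=-2\log2 .
\]
At $z=-i\theta K$ we have
$-z(\gamma+\log z)=\frac\pi2|\theta K|+i\theta K(\gamma+\log|\theta K|)$. Hence
\[
 \Lambda(1)=m_1\Bigl(\sqrt\pi|\theta|-i\theta\frac{\log2}{\sqrt\pi}\Bigr)+o(1).
\]
Since $\Lambda$ is bounded, Proposition~\ref{prop:LK} gives
$\Phi(1)=e^{-\Lambda(1)}+o(1)$.

Finally take $\theta=\theta_0/m_1$, with $\theta_0\ne0$ fixed. The variable
$\mathcal L(\varphi)$ corresponds to $-i\theta\Delta$ plus a nonnegative term that
tends to zero in probability. So $\E e^{i\theta_0\Delta/m_1}\to\E e^{i\theta_0\Xi}$.
Use \eqref{eq:Delta} and $m_1/D(\phi)\to1$. \qed

\section{The maximum in the auxiliary model}\label{sec:max}
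Let $\kappa\in\{1,2\}$. Call $g$ \emph{admissible} if $\|g\|_{H^2}^2\le\ell$, if $g$
is supported in $t\le|\xi|\le t^{40}$, and, for $\kappa=2$, if
$g(-\xi)=\overline{g(\xi)}$. Then $\phi=|g|^2$ is a smooth weight. Put
$Z_s=(gF_s^{(t+3)})^\vee$ and $Z=Z_{t+4}$. Define
\[
 Z^*=\sup_{e^{t/\ell^3}\le u\le e^t}|Z(u)|^2,\qquad
 Z_*=\Bigl(\sup_{e^t/2\le u\le e^t}\re Z(u)\Bigr)_+^2 .
\]

\begin{theorem}\label{thm:max}
For admissible $g$, the following hold with high probability. First,
$Z^*\le\kappa e^{-\gamma}tW_t+t^{0.49}$. Second, if $\sqrt t\,W_t\ge1/\ell$, then
\[
 \kappa e^{-\gamma}tW_t-t^{-0.005}\le Z_*\le Z^*\le\kappa e^{-\gamma}tW_t+t^{-0.005}.
\]
\end{theorem}

\subsection{Localization in scale}
Lemma~\ref{lem:max}(ii), applied to $i\xi gF_s^{(t+3)}$, gives
$\|Z'\|_\infty\le t^C$ with high probability. We may therefore restrict $u$ to the
set $\mathcal N$ of points of $e^{-\ell}\mathbb Z$ that lie in a window. For
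$u\in\mathcal N$, choose $\lambda\in t+\mathbb Z$ with
$e^{\lambda-1}<u\le e^\lambda$, and put $T_u=[\lambda-\ell,\lambda+2]$.

\begin{lemma}\label{lem:local}
The expectation of $\max_{u\in\mathcal N}|Z(u)-\mathcal I[gF\1_{T_u}](u)|$ is negligible.
\end{lemma}

\begin{proof}
We have $|Z_0(u)|\le\|g'\|_1/u$. Fix $\lambda$. For $s\le\lambda-\ell$, the bracket
density of $Z_s(u)$ is at most
\[
 Ce^{-s}\int_{x\ge e^{\lambda-2}}|Z_s(x)|^2dx\le Ce^{-s-2\lambda}\|(gF_s)'\|_2^2 .
\]
By \eqref{eq:der} its mean is $\lesssim e^{-2\ell}$. For $s\ge\lambda+2$, the bracket
density is at most $Ce^{-s}\int_{x\le-e^\lambda}|Z_s(x)|^2dx$. By \eqref{eq:two}
its mean is at most $C\int_{x\le-e^\lambda}|Z_0|^2\lesssim e^{-2\lambda}$. Apply
Lemma~\ref{lem:max}(i) and sum over $\lambda$.
\end{proof}

\subsection{One partition for each window}
Fix a window, with the notation of Section~\ref{sec:windows}. For $s\ge b$, split
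$gF_s$ into parts that start far from the barrier and near it:
\[
 A_s^{\rm f}=\eta(R_b-\ell')\,gF_s,\qquad A_s^{\rm n}=gF_s-A_s^{\rm f}.
\]
Let $\mu(d\xi)=e^{-b}|A_b^{\rm f}|^2d\xi$, with total mass $|\mu|$ and
$\widehat\mu(u)=\int e^{iu\xi}\mu(d\xi)$. The measure $\phi w_b\,d\xi-\mu$ is
positive, with mass at most $N_b$.

Partition the line into the symmetric cells $\{j\le e^{b-\ell}|\xi|<j+1\}$. A cell
is \emph{heavy} after the first time at which its contribution to $N_s$ reaches
$\sigma$. Until then it is \emph{light}. Let $A_s^{\rm l}$ be the restriction of
$A_s^{\rm n}$ to the light cells. Define
\[
 \widetilde A=A^{\rm f}+A^{\rm l},\qquad
 \widetilde Z(u)=\mathcal I[\widetilde A\1_{T_u}](u),\qquad\delta=d^{0.97}t^{-3/2},
\]
\[
 \varepsilon_s=\Bigl(\max_{u,u'\in\mathcal N}
 \bigl|q_s[\widetilde A,\widetilde A](u,u')-p_s(u)\widehat\mu(u-u')\bigr|-\delta\Bigr)_+ .
\]
For $u$ in the window, $T_u$ lies in $T=[b+L/2,\,b+3L]$.

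\begin{proposition}\label{prop:window}
With high probability, in every window $\int_T\varepsilon_s\,ds<t^{-10}$, and
\[
 |Z(u)-\widetilde Z(u)|\le d^{0.97}t^{-3/4}
\]
for all points $u\in\mathcal N$ of that window.
\end{proposition}

\begin{proof}
We may assume that $N_b\le\sigma$. By Doob's inequality and \eqref{eq:sum}, with
high probability
\begin{equation}\label{eq:N}
 \sup_{s\ge b}N_s\le d^{1.02}t^{-3/2}\quad\text{in every window}.
\end{equation}
All further exceptional events will have negligible probability.

\emph{The light cells.}
Let $x_J(s)$ be the contribution of the cell $J$ to $N_s/\sigma$, stopped when it
reaches one. Put $x=\sum_Jx_J$ and $Y=\sum_J(x_J-x_J^2/4)$. Then
$\frac34x\le Y\le x$, and $Y$ has drift $-\frac14\sum_Jd\langle x_J\rangle$. For
cells that are neither equal nor adjacent, the kernel in \eqref{eq:cov} is
$O(e^{-\ell})$. Hence
\[
 d\langle Y\rangle\le3\sum_Jd\langle x_J\rangle+Ce^{-\ell}x^2\,ds .
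\]
By It\^o's formula, $\exp(Y/6-Ce^{-\ell}\ell^2(s-b))$ is a supermartingale until $x$
reaches $\ell$. So $x\le\ell$ on $[b,b+3L]$, except with probability
$Ce^{-\ell/8}$. On that event at most $\ell$ cells become heavy, and
\begin{equation}\label{eq:light}
 e^{-s}\|A_s^{\rm l}\|_2^2\le\ell\sigma .
\end{equation}

\emph{The heavy cells.}
Order them by the times at which they become heavy. The restriction of $A^{\rm n}$
to the $j$th one, from that time on, is predictable. It is supported in two
intervals of length $e^{\ell-b}$. For each of the $L$ possible sets $T_u$, apply
Lemma~\ref{lem:max}(ii) with $p=3L$ and $Q=(\ell+2)d^{1.02}t^{-3/2}$. The heavy cells
contribute $\lesssim d^{0.96}t^{-3/4}$ in total. With Lemma~\ref{lem:local}, this
proves the second assertion.

\emph{The cross terms.}
By \eqref{eq:q} and \eqref{eq:light}, $|q_s[A^{\rm l},A^{\rm l}]|\le C\ell\sigma$.
Split $A^{\rm f}$ according to whether $R_b\le\ell'+2$. By \eqref{eq:N}, the cross
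term of the first part with $A^{\rm l}$ is $\lesssim d^{0.965}t^{-3/2}$. These
terms sum to less than $\delta$. On $\Omega_t$, the second part is at distance at
least $t^{-2}e^{-b}$ from the support of $A^{\rm l}$. Its cross term is at most
$Ct^2e^{b-s}W_s$, which has negligible mean for $s\in T$.

\emph{The far part stays away from the barrier.}
Let $\zeta$ be the first time $s\ge b$ at which $R_s(\xi)\le\ell$ for some
$\xi\in\operatorname{supp}g$ with $R_b(\xi)\ge\ell'$. Put $\theta=L^{-1/2}$ and
\[
 Y_s'=\int_{t/2\le|\xi|\le2t^{40}}\1_{\{R_b\ge\ell'-1\}}w_se^{-\theta R_s}\,d\xi .
\]
For $\kappa=1$, $w_se^{-\theta R_s-\theta^2s}$ is a martingale. For $\kappa=2$ the
same holds up to a deterministic factor bounded above and below. Also
$\E Y'_b\le t^Ce^{-3\ell}$. On $\Omega_t\cap\{\zeta\le b+3L\}$, the gradient bound
gives $Y'_\zeta\ge t^{-2}e^{-(1+\theta)(\ell+1)}$. By Doob's inequality,
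$\{\zeta>b+3L\}$ is overwhelming.

\emph{The far brackets.}
Fix $s\in T$ and write $A=A^{\rm f}$. By \eqref{eq:two}, for $b\le r\le s$,
\[
 U_r:=\E\bigl[q_s[A,A](u,u')\mid\F_r\bigr]
 =\int(\psi_s*\nu_{r,s})(x)\,\check A_r(u-x)\overline{\check A_r(u'-x)}\,dx .
\]
The coefficient of $\sqrt{\psi_r(v)}\,\mathbb W(dr,dv)$ in this martingale is
\[
 \int\check A_r(u-v-x)\,(\psi_s*\nu_{r,s})(x)\overline{\check A_r(u'-x)}\,dx,
\]
and there is a symmetric term with the conjugate noise. We have
$\|\psi_s*\nu_{r,s}\|_\infty\le Ce^{-r}$. By Plancherel, the $L^2(dv)$ norm of the
coefficient is at most $Ce^{-r}\|A_r\|_\infty\|A_r\|_2$. Before $\zeta$, the bracket
density of $U$ is therefore at most
\[
 Ce^{-3r}\|A_r\|_\infty^2\|A_r\|_2^2\le Cte^{-\ell}W_r,
\]
for all $u,u'$. By Lemma~\ref{lem:max}(i),
$\E\max_{u,u'}|U_{s\wedge\zeta}-U_b|$ is negligible.

Finally, replace $p_s(x)$ by $p_s(u)$ in $U_b$. The result is
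$p_s(u)\widehat\mu(u-u')$. By Lemma~\ref{lem:renewal}, the error is at most
$Ce^{-b-s}\|\partial_\xi A_b\|_2\|A_b\|_2$. By \eqref{eq:der} this has mean
$\lesssim e^{b-s}$. Integrate over $s\in T$ and use Markov's inequality.
\end{proof}

\subsection{The upper bounds in Theorem~\ref{thm:max}}
On the events of Propositions~\ref{prop:coarse} and~\ref{prop:window},
Lemma~\ref{lem:renewal} bounds the bracket of $\widetilde Z(u)$ by the
$\F_b$-measurable quantity $Q=e^{-\gamma}W_b+2\ell\delta$. The $i$th window contains
at most $e^{t_i+\ell}$ points of $\mathcal N$. Apply the exponential martingale
inequality to the real projections of $\widetilde Z(u)$ in $\lceil t^2\rceil$
equally spaced directions. Each has bracket at most $\kappa Q/2$. Outside an event
of negligible probability,
\[
 |\widetilde Z(u)|^2\le\kappa Q\,(t_i+3\ell)\qquad\text{throughout the window}.
\]

Put $v=\sqrt t\,W_t$. Proposition~\ref{prop:coarse}(i) gives
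\begin{equation}\label{eq:tb}
 |t_iW_{b_i}-v\sqrt{t_i}|\lesssim d_i^{0.9}t^{-1/2}.
\end{equation}
In particular $|\widetilde Z(u)|\lesssim t^{1/4}$. Now restore the heavy cells, and
use $\sqrt{t_i}\le\sqrt t-(t-t_i)/(2\sqrt t)$. In the $i$th window,
\[
 |Z(u)|^2\le\kappa e^{-\gamma}tW_t
 +\frac{d_i^{0.98}-\frac12\kappa e^{-\gamma}v\,(t-t_i)}{\sqrt t}.
\]
The fraction is always at most $t^{0.48}$. If $d_i=\sqrt t$, it is at most
$t^{-0.01}$. If $d_i>\sqrt t$ and $v\ge1/\ell$, it is negative. This proves both
upper bounds.

\subsection{The lower bound in Theorem~\ref{thm:max}}
Use the window $i=0$. There $\sigma=t^{-1.045}$ and $\delta=t^{-1.015}$. Choose
$u_1,\dots,u_m\in\mathcal N\cap[e^t-e^{t-2\ell},e^t]$, separated by at least
$e^{t^{0.1}}$, with $\log m=t-O(t^{0.1})$. Put
$r_{jk}=\re\widehat\mu(u_j-u_k)/|\mu|$.

By Proposition~\ref{prop:coarse}, the event $\{v\ge1/\ell\}$ is contained, up to
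probability $o(1)$, in the following $\F_b$-measurable event:
$(2\ell)^{-1}\le\sqrt t\,|\mu|\le2\ell^3$, and for $j\ne k$,
\begin{equation}\label{eq:corr}
 |r_{jk}|\le
 \begin{cases}
 1/4&\text{always},\\
 t^{-0.45},&\log|u_j-u_k|\ge t/2,\\
 t^{-0.54},&\log|u_j-u_k|\ge t-t^{0.6}.
 \end{cases}
\end{equation}
Condition on $\F_b$, on this event.

\emph{The Gaussian maximum.}
Let $\Gamma$ be a centered Gaussian vector with covariance $(r_{jk})$. Let
$\Gamma'$ have unit variances and all correlations equal to $r_*=t^{-0.54}$. The
normal comparison lemma \cite[Theorem 4.2.1]{LLR} gives
\[
 \Prob(\max\Gamma\le y)-\Prob(\max\Gamma'\le y)
 \le C\sum_{j<k:\ r_{jk}>r_*}e^{-y^2/(1+r_{jk})}.
\]
Take $y=\sqrt{2t}-t^{-0.03}$. By \eqref{eq:corr}, pairs at distance below $e^{t/2}$
contribute at most $e^{1.5t-1.6t+o(t)}$. The other pairs with $r_{jk}>r_*$
contribute at most $\exp(-t^{0.6}+O(t^{0.55}))$.

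Write $\Gamma'_j=\sqrt{r_*}\,g_0+\sqrt{1-r_*}\,g_j$ with independent standard
Gaussians. On an overwhelming event, $\max_{j\ge1}g_j\ge\sqrt{2t}-t^{-0.3}$ and
$\sqrt{r_*}|g_0|\le t^{-0.2}$. Then $\max\Gamma'>y$. It follows that
\begin{equation}\label{eq:Emax}
 \E\max\Gamma\ge\sqrt{2t}-2t^{-0.03}.
\end{equation}

\emph{Comparison of increments.}
We adapt Chatterjee's proof \cite{Chatterjee} of the Sudakov--Fernique inequality.
All $u_j$ have $T_{u_j}=[t-\ell,t+2]$, and on this interval
$p_s(u_j)=p_s(e^t)+O(e^{-\ell})$. Put
\[
 \pi_s=\tfrac\kappa2\bigl(p_s(e^t)|\mu|-4\delta\bigr)_+ .
\]
Let $Y_s^j$ be the martingale whose terminal value is $\re\widetilde Z(u_j)$, up to
the time at which $\int_{t-\ell}^s\varepsilon_r\,dr$ reaches $t^{-10}$. After that
time, continue it with independent Gaussian noise of covariance density
$\pi_sr_{jk}$, and set $\varepsilon_s=0$. With high probability this continuation is
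not used. Since $r_{jk}\le1/4$,
\begin{equation}\label{eq:incr}
 \frac d{ds}\langle Y^j-Y^k\rangle_s\ge2\pi_s(1-r_{jk})-4\varepsilon_s\qquad(j\ne k).
\end{equation}

Let $S(x)=t^{-2}\log\sum_je^{t^2x_j}$. It is within $1/t$ of $\max_jx_j$. Put
\[
 \Psi(s,x)=\E\,S\Bigl(x+\bigl(\textstyle\int_s^{t+2}\pi_r\,dr\bigr)^{1/2}\Gamma\Bigr).
\]
The Hessian of $\Psi$ has zero row sums. Its off-diagonal entries are nonpositive,
with total absolute value at most $t^2$. The drift of $\Psi(s,Y_s)$ is therefore
\[
 \frac14\sum_{j\ne k}|\partial_{jk}\Psi|
 \Bigl(\frac d{ds}\langle Y^j-Y^k\rangle_s-2\pi_s(1-r_{jk})\Bigr)\ge-t^2\varepsilon_s,
\]
by \eqref{eq:incr}. Write $Y^*=\max_jY^j_{t+2}$ and
$y_*=(\kappa e^{-\gamma}t|\mu|)^{1/2}$. We have $\delta/|\mu|\lesssim t^{-0.515}$.
Lemma~\ref{lem:renewal} and \eqref{eq:Emax} now give
\[
 y_*-\E Y^*\lesssim t^{-0.265}.
\]

Each $Y^j$ has bracket at most $\frac\kappa2(e^{-\gamma}|\mu|+2\ell\delta)$. The
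exponential inequality and $m\le e^t$ give $\E(Y^*-y_*)_+\lesssim t^{-0.265}$. Hence
$\E|Y^*-y_*|\lesssim t^{-0.265}$. By Markov's inequality and
Proposition~\ref{prop:window}, $\sqrt{Z_*}\ge y_*-t^{-0.26}$ except with probability
$o(1)$. Finally $|t|\mu|-tW_t|\lesssim t^{-0.045}$, by \eqref{eq:tb} and
$N_b\le\sigma$. Squaring completes the proof of Theorem~\ref{thm:max}. \qed

\section{Transfer to random multiplicative functions}\label{sec:transfer}
Besides the prime number theorem with its classical error term, we use three
results. Each holds in both models.
\begin{enumerate}
\item[(R1)] Almost surely $M(z)^2/z=O(\sqrt{\log_2z}\,(\log_3z)^3)$
\cite[Theorem 1.1]{Verreault}.
\item[(R2)] There is $c_0\in(0,1)$ such that, with $x_j=\lfloor\exp(j^{c_0})\rfloor$,
almost surely $\max_{x_{j-1}<z\le x_j}|M(z)-M(x_{j-1})|=O(\sqrt{x_j}/\log x_j)$. See
\cite[Lemma 2.3]{LTW}, and \cite[Section 2]{Verreault} for both models.
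\item[(R3)] For each $\varepsilon>0$ there is $c>0$ such that
$\Prob(M^*(x)\ge c\sqrt{\log_2x})\ge1-\varepsilon$ for all large $x$. This is
contained in \cite[Theorem 2]{HarperLarge}.
\end{enumerate}
Define $t$, $v_0$ and $y_0$ by
\[
 v_0=t^{20},\qquad\log x=v_0e^t,\qquad\log y_0=v_0/e .
\]
Thus $\log_2x=t+20\log t$. For $n\ge1$ put $y_n=\exp(v_0e^n)$.

\subsection{Gaussian coupling of the large primes}
Let $F_-$ be the exponential formed as in Section~\ref{sec:model} from the noise
on $\{s<0,\ v>1/e\}$. Then $F_-F^{(n)}_{n+1}$ uses all the noise with
$1/e<v\le e^n$, whose variance density in $v$ is $1/v$.

\begin{lemma}\label{lem:primes}
One can couple $f$ with $\mathbb W$, keeping $\mathbb W$ independent of
$(f(p))_{p\le y_0}$, so that for $1\le n\le\frac32t^2$ and $|\tau|\le2e^{t^2}$,
\[
 \E\bigl|P_{y_n}(\tau)-P_{y_0}(\tau)\,(F_-F^{(n)}_{n+1})(v_0\tau)\bigr|^2\le e^{-t^3/10}.
\]
\end{lemma}

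\begin{proof}
Cover $(v_0/e,e^{2t^2}]$ by consecutive intervals $J$ of length $e^{-t^3}$. Compare
\[
 \sum_{\log p\in J}\frac{f(p)}{\sqrt p}\qquad\text{with}\qquad
 \iint_{v_0v\in J}\sqrt{\psi_s(v)}\,\mathbb W(ds,dv).
\]
By the prime number theorem their variances differ by $O(e^{-ct^{10}})$. In the
complex case both have isotropic covariance. Lindeberg's replacement argument
puts the first sum within Wasserstein distance $C(\sum_{p>y_0}p^{-3/2})^{1/3}$ of a
Gaussian with its own covariance. So the two variables can be coupled with $L^1$
error $O(e^{-c't^{10}})$. Do this independently for the at most $e^{2t^3}$
intervals. Then sample $\mathbb W$ conditionally on these integrals.

Expand the logarithm of $P_{y_n}/P_{y_0}$. In the linear terms, and in the Gaussian
integral, freeze the phase on each $J$. This costs $e^{-t^3+O(t^2)}$ in $L^2$. The
last incomplete interval costs $O(e^{-t^3/2})$. The cubic remainder and the Steinhaus
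quadratic terms are $O(y_0^{-1/2})$ in $L^2$. The Rademacher quadratic terms sum
to $-\frac12\sum p^{-1-2i\tau}$. By the same partition, this agrees with the It\^o
correction $-\frac12\int e^{-2iv_0\tau v}dv/v$ up to $O(e^{-t^3/2})$.

Thus the two logarithms differ by at most $e^{-t^3/3}$ in $L^1$. Both exponentials
have fourth moment $e^{O(t^2)}$. Conclude with
$|e^a-e^{a'}|\le\min(1,|a-a'|)(|e^a|+|e^{a'}|)$ and Cauchy--Schwarz.
\end{proof}

Fix a smooth even $\vartheta$ with $\1_{[-1,1]}\le\vartheta\le\1_{[-2,2]}$. With
$\tau=\xi/v_0$, put
\[
 g_0(\xi)=\frac{P_{y_0}(\tau)F_-(\xi)}{\sqrt{2\pi}\,v_0\,(1/2+i\tau)},\qquad
 g=\bigl(\vartheta(t^{-10}\tau)-\vartheta(t^{10}\tau)\bigr)g_0,\qquad\phi=|g|^2 .
\]
Orthogonality and Mertens' estimates give $\E|P_{y_0}^{(j)}(\tau)|^2\le Cv_0^{2j+1}$
for $j\le2$. So $\E\|g\|_{H^2}^2\le C$, and $g$ is admissible with probability
$1-O(1/\ell)$. On the exceptional event we replace $g$ by zero. The function $g$ is
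independent of the noise at positive times. For $\kappa=2$, the symbol $D(\phi)$
refers to the stationary field and weight of Section~\ref{sec:stat}.

\subsection{Transfer of the energy}

\begin{proposition}\label{prop:energy}
The limit \eqref{eq:V} exists in probability and is finite. With high probability,
\[
 |\mathcal E(x)-e^{-\gamma}W_t(\phi)|\le t^{-5/4},\qquad
 |V-e^{-\gamma}\pi^{-1/2}D(\phi)|\le Ct^{-2/3}.
\]
\end{proposition}

\begin{proof}
Let $t\le n\le\frac32t^2$ and $W_n^\sharp=e^{-n}\int\phi|F^{(n)}_{n+1}|^2$. Since
$\E|P_y(\tau)|^2\le C\log y$, the ranges $|\tau|\le2t^{-10}$ and $|\tau|\ge t^{10}$
contribute a mean $O(t^{-10})$ to $\mathcal E(y_n)$. By Lemma~\ref{lem:primes},
$|\mathcal E(y_n)-e^{-\gamma}W_n^\sharp|\le t^{-9}$ with probability $1-O(1/\ell)$.

Both $W_n^\sharp$ and $W_n$ have conditional mean $W_{n-1}$ given $\F_{n-1}$. Split
them according to whether $R_{n-1}>\ell$. By \eqref{eq:bracket}, the first parts
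have conditional variance at most $Cte^{-\ell}W_{n-1}$. By \eqref{eq:ballot}, and
\eqref{eq:couple} if $\kappa=2$, the conditional means of the second parts are at
most $n^{-1.4}$ with probability $1-O(1/\ell)$. Hence
\[
 \Prob\bigl(|\mathcal E(y_n)-e^{-\gamma}W_n|>n^{-5/4}\bigr)\le C/\ell .
\]
The case $n=t$ is the first estimate. Together with Theorem~\ref{thm:SH}(iii) and
\eqref{eq:ballot}, we also get
\begin{equation}\label{eq:crit}
 \Prob\bigl(|\sqrt{\log_2y_n}\,\mathcal E(y_n)-e^{-\gamma}\pi^{-1/2}D(\phi)|>n^{-1/3}\bigr)\le C/\ell .
\end{equation}

Write $V_r=\sqrt r\,\mathcal E(\exp e^r)$. By \eqref{eq:crit}, for large $r$ and
$r\le r'\le r^2$,
\[
 \Prob(|V_{r'}-V_r|>Cr^{-1/3})\le C(\log r)^{-3}.
\]
This statement concerns $f$ alone. Summing along $r,r^2,r^4,\dots$ shows that $V_r$
has a limit $V$ in probability, and that the same bound holds with $V$ in place
of $V_{r'}$. Use it at $r=(\log_2x)^2$, together with \eqref{eq:crit}.
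\end{proof}

\subsection{Transfer of the partial sums}

\begin{lemma}\label{lem:sums}
With high probability, $|e^{-u/2}M(e^u)-Z(u/v_0)|\le t^{-2}$ for all
$u\in[v_0e^{t/\ell^3},\log x]$.
\end{lemma}

\begin{proof}
Let $y=y_{t+3}$ and $B=e^{t^2}$. Let $S(u)$ be $e^{-u/2}$ times the sum of $f(n)$ over
$n\le e^u$ with no prime factor above $y$. It equals $e^{-u/2}M(e^u)$ for
$u\le\log y$. Its Fourier transform is $P_y(\tau)/(1/2+i\tau)$. Let $K_B$ have
Fourier transform $\vartheta(\tau/B)$.

In the stated range, the gaps between the numbers $\log x_j$ in (R2) are at least
$e^{-Ct}$. By (R1) and (R2), $S(u+h)-S(u)$ is negligible for $|h|\le B^{-1/2}$,
uniformly in $u$, with high probability. The other values of $h$ contribute at most
$CB^{-1}(\|S\|_2+|S(u)|)$ to $S*K_B(u)-S(u)$. Since $\E\|S\|_2^2\le C\log y$, we may
replace $S$ by $S*K_B$.

By Lemma~\ref{lem:primes}, we may then replace $S*K_B(u)$ by
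$((g+g_1)F^{(t+3)}_{t+4})^\vee(u/v_0)$, where
\[
 g_1=\bigl(\vartheta(\tau/B)-\vartheta(t^{-10}\tau)+\vartheta(t^{10}\tau)\bigr)g_0 .
\]
We have $\E\|g_1\|_2^2\le Ct^{-10}$ and $\E\|g_1'\|_1\le t^C$. The second bound makes
$\check g_1(u/v_0)$ negligible. For the martingale part, apply
Lemma~\ref{lem:max}(ii) with $p=2t^2$ and $Q=t^{-8}$. It is $O(t^{-3})$ with high
probability.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By (R1), the values of $z$ with $\log z\le v_0e^{t/\ell^3}$ contribute
$O(\sqrt{t/\ell})$ to $M^*(x)$. Lemma~\ref{lem:sums}, the first assertion of
Theorem~\ref{thm:max} and Proposition~\ref{prop:energy} give
$M^*(x)\le(\kappa V+o(1))\sqrt t$ in probability. By (R3), $V>0$ almost surely. This
completes the proof of \eqref{eq:V}.

It follows that $\sqrt t\,W_t\ge1/\ell$ with high probability, and that the small
values of $z$ do not affect the maximum. The second assertion of
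Theorem~\ref{thm:max} and Lemma~\ref{lem:sums} now give
\begin{equation}\label{eq:final}
 M^*(x)=\kappa e^{-\gamma}tW_t(\phi)+o(1)\qquad\text{in probability}.
\end{equation}
The bounds on $Z_*$ give the same formula for the one-sided supremum over
$[\sqrt x,x]$. Finally use the first estimate of Proposition~\ref{prop:energy} and
$\mathcal E(x)\log t\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By \eqref{eq:final}, Proposition~\ref{prop:energy} and $\sqrt{\log_2x}-\sqrt t\to0$,
\[
 \frac{M^*(x)}{\kappa V}-\sqrt{\log_2x}
 =\sqrt t\left(\frac{\sqrt{\pi t}\,W_t(\phi)}{D(\phi)}-1\right)+o(1)
 \qquad\text{in probability}.
\]
Since $0<V<\infty$, Theorem~\ref{thm:cauchy} applies, through \eqref{eq:couple} when
$\kappa=2$. The limit in law is $\Xi$.

Now condition on an event of positive probability that depends on finitely many
$f(p)$. For large $t$ these primes are below $y_0$. So $\phi$ is still independent
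of the field, and all convergences in probability persist. The conditional limit
is again $\Xi$. Every event in $\sigma(f)$ can be approximated in probability by such
events. This proves stable convergence.
\end{proof}

\appendix
\section{Supporting estimates for the auxiliary field}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:max}]
For (i), normalize so that $\E Q=1$. Split according to whether $Q\le y^{3/2}$. The
exponential martingale inequality gives
\[
 \Prob(\max_j|U^j|>y)\le4me^{-\sqrt y/4}+y^{-3/2}.
\]
Integrate the minimum of this bound and one.

For (ii), stop the integrand when $\int e^{-s}\|A_s\|_2^2ds$ reaches $Q$. Let $Q(u)$
be the bracket of $\mathcal I[A](u)$. Then $Q(u)\le CQ$ and
$\int Q(u)\,du\le e^{s_1}Q$. By the Burkholder--Davis--Gundy inequality,
\[
 \E\|\mathcal I[A]\|_p^p\le(Cp)^{p/2}\,\E\int Q(u)^{p/2}du\le e^{s_1}(C'pQ)^{p/2}.
\]
A function with spectrum in an interval of length $B$ is reproduced by convolution
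with a modulated Schwartz kernel of width $1/B$. So H\"older's inequality gives
$\|\mathcal I[A]\|_\infty\le CB^{1/p}\|\mathcal I[A]\|_p$. Apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:renewal}]
The bounds on $p_s$ and $p_s'$ follow from those on $\psi_s$ and from the mass of
$\nu_{b,s}$. By scaling we may take $b=0$. Write $\nu_{0,s}=\delta_0+\omega_s(u)du$
and $a_s(v)=v\int_0^s\psi_r(v)dr$, so that $0\le a_s\le1$. Multiplication by $u$ is a
derivation for convolution. Hence
\[
 u\,\omega_s(u)=(a_s*\nu_{0,s})(u),\qquad\partial_s\omega_s=p_s .
\]
In particular $\omega_{\lambda-\ell}(u)\le e^{\lambda-\ell}/u\le e^{1-\ell}$. Also
$\omega_{\lambda+2}(u)=\omega_\infty(u)$, by the support of $\psi_s$.

Put $A(u)=\nu_{0,\infty}([0,u])$. Since
$\1_{[e,\infty)}\le a_\infty\le\1_{[1/e,\infty)}$, we have $A(u)\le\max(1,eu)$ and
$A(u-e)\le uA'(u)\le A(u)$. Thus $A'$ is bounded and $(A/u)'=O(u^{-2})$. It follows
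that $\omega_\infty(u)=c+O(1/u)$. By evenness of $\chi$,
$\int(a_\infty(v)-\1_{\{v\ge1\}})\,dv/v=0$. Therefore
\[
 c=\lim_{z\downarrow0}z\int e^{-zu}\nu_{0,\infty}(du)
 =\lim_{z\downarrow0}z\exp\int_1^\infty e^{-zv}\frac{dv}v=e^{-\gamma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:barrier}]
The function $\partial_\xi(R_s+X_s)$ is deterministic and $O(e^s)$. Consider
$e^{-j}\partial_\xi X_s(\xi)$ on a box $[j,j+1]\times J$ with $|J|=e^{-j}$. After
rescaling the box, its variance is bounded and its canonical metric is uniformly
H\"older. By the inequalities of Dudley and Borell, its supremum in absolute value
exceeds $t^2/2$ with probability at most $Ce^{-ct^4}$. At most $t^Ce^{t^3}$ boxes
cover $s\le t^3$, $|\xi|\le3t^{40}$. This proves the gradient bound.

On that event, $R_s(\xi)\le-\ell$ at some $|\xi|\le2t^{40}$ implies
$\int_{|\xi|\le3t^{40}}w_s\ge t^{-2}e^{\ell-1}$. This integral is a positive
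martingale of mean $6t^{40}$. Apply Doob's inequality.
\end{proof}

\end{document}
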